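\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mh}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\numberwithin{equation}{section}

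\title{Polynomial stability for virtually nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every finitely generated virtually nilpotent group is polynomially stable, both in permutations and in the normalized Hilbert--Schmidt norm. That is, an approximate solution of the defining relations with defect $\delta$ lies within $C\delta^{1/C}$ of an exact solution of the same size, where $C$ depends only on the presentation. This extends a theorem of Becker and Mosheiff on abelian groups, and gives the first rates we know of in the stability theorems of Becker, Lubotzky and Thom and of Levit and Vigdorovich for non-abelian nilpotent groups. We also show that a virtually polycyclic group is polynomially stable in permutations only if it is virtually nilpotent.
\end{abstract}

\section{Introduction}

A system of equations is \emph{stable} if each of its approximate solutions is close to an exact one. Suppose the equations are the defining relations of a group $G$, and the unknowns are permutations or unitary matrices of arbitrary size. Then stability is a property of $G$, and over the last decade it has been tied to invariant random subgroups, to character theory and to property testing.

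For amenable groups the qualitative theory is well developed. Arzhantseva and P\u{a}unescu \cite{AP} proved that finitely generated abelian groups are stable in permutations. Becker, Lubotzky and Thom \cite{BLT} extended this to virtually polycyclic groups. In the Hilbert--Schmidt norm, Hadwin and Shulman \cite{HS} gave a criterion in terms of traces and verified it for virtually abelian groups and the Heisenberg group. It was then verified for finitely generated nilpotent groups by Eckhardt and Shulman \cite{ES}, and for finitely generated virtually nilpotent groups by Levit and Vigdorovich \cite{LV}. These proofs rest on compactness. They do not say how small the defect has to be.

Much less is known about rates. Becker and Mosheiff \cite{BM} proved that finitely generated abelian groups are \emph{polynomially} stable in permutations (Definition \ref{def:stable}). Polynomial bounds for commuting matrices in the Hilbert--Schmidt norm go back to Glebsky \cite{Glebsky}. For infinitely presented groups one must also count the relations that are tested. In that setting Dogon and Vidick \cite{DV} obtained polynomial Hilbert--Schmidt bounds for the lamplighter group, while \cite{Bradford,DLV} contain stable groups with arbitrarily poor bounds. To our knowledge, the problem of whether nilpotent groups are polynomially stable has remained open in both settings, even for the integer Heisenberg group.

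The main results of this paper (Theorems \ref{thm:perm} and \ref{thm:HS}) show that every finitely generated virtually nilpotent group is polynomially stable in permutations and in the Hilbert--Schmidt norm. No points or dimensions have to be added. For permutations this is the end of the road among virtually polycyclic groups: Theorem \ref{thm:converse} shows that all the others have at best a logarithmic rate.

Our strategy comes from a different subject. Building on \cite{EM}, Eckhardt, Gillaspy and McKenney \cite{EGM} bounded the decomposition rank of $C^*(G)$ for finitely generated virtually nilpotent $G$. They fiber $C^*(G)$ over the characters of the center of a finite index nilpotent subgroup, and pass to the stabilizer of a character. If the character has infinite kernel, the fiber comes from a group of smaller Hirsch length and induction applies. If it is faithful, the fiber is a finite sum of simple algebras with unique trace, and the finite extension is treated by separating outer from inner automorphisms. A similar alternative appears in the qualitative arguments of \cite{ES,LV}.

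We run this argument at a finite scale. A central character now counts as unfaithful when it is very close to $1$ on a short nontrivial element. In that case we pass to a quotient group at polynomial cost. There are at most $h(G)$ such steps, where $h(G)$ is the Hirsch length, so the total cost is still polynomial. In the remaining case the trace nearly vanishes on all short outer elements, and hence nearly agrees with a trace of a finite quotient of polynomial order.

In \cite{EGM} the faithful fibers are handled by classification theory, which gives no estimates, so we need a replacement. For permutations it is a tiling argument in the spirit of \cite{BM}. For unitaries it is Proposition \ref{prop:match}, which turns nearly equal traces into nearly conjugate representations with polynomial bounds. Its proof combines Haagerup's method of random intertwiners \cite{Haagerup} with a random matrix estimate of Bandeira, Boedihardjo and van Handel \cite{BBH}.

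The paper is arranged as follows. Section \ref{sec:prelim} fixes notation and lists the results we quote. Section \ref{sec:structure} contains the algebra common to both settings. Permutations are treated in Section \ref{sec:perm}, and unitaries in Sections \ref{sec:match} and \ref{sec:HS}. Section \ref{sec:poly} proves the converse, and Section \ref{sec:comments} raises some questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and Definitions}
Fix a finite presentation $G=\langle S\mid\mathcal R\rangle$. We write $|g|$ for word length and $B_r=\{g\in G:|g|\le r\}$. The trace $\Tr$, the trace norm $\|\cdot\|_1$ and the Hilbert--Schmidt norm $\|\cdot\|_2$ are \emph{not} normalized. Representations are always unitary.

\begin{definition}\label{def:stable}
Give $\Sym(n)$ the metric $d(x,y)=\frac1n\#\{i:x(i)\ne y(i)\}$, and give $U(n)$ the metric $d(x,y)=n^{-1/2}\|x-y\|_2$. Let $f$ be a map from $S$ to one of these groups, extended to words. Put
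\[
\df(f)=\max_{w\in\mathcal R}d(f(w),1),\qquad \dist(f)=\inf_\sigma\max_{s\in S}d(f(s),\sigma(s)),
\]
where $\sigma$ runs over the homomorphisms from $G$ to the same group. We call $G$ \textbf{polynomially permutation stable} if there is a $C$ such that $\dist(f)\le C\df(f)^{1/C}$ for all $n$ and all $f:S\to\Sym(n)$. Using $U(n)$ instead defines \textbf{polynomial Hilbert--Schmidt stability}.
\end{definition}

\subsubsection{}
Until Section \ref{sec:poly}, $G$ is virtually nilpotent of Hirsch length $h$. A \textbf{constant} is a positive number that depends only on the presentation and on the choices made in Section \ref{sec:nilfacts}. The letter $C$ denotes a constant that may change from line to line. We write $\poly(x,y,\dots)$ for a nonnegative number that is at most $(2+x+y+\cdots)^C$. Polynomial stability says exactly that, for $0<\eps<1$, we have $\dist(f)\le\eps$ as soon as $\df(f)\le1/\poly(1/\eps)$.

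\subsection{Nilpotent group facts}\label{sec:nilfacts}
The group $G$ has polynomial growth, so $|B_r|\le\poly(r)$. It also has a polynomial Dehn function \cite{GHR}. Both metrics above are bi-invariant, so
\begin{equation}\label{eq:dehn}
d(f(w),f(w'))\le\poly(r)\df(f)
\end{equation}
whenever $w$ and $w'$ are words of length at most $r$ that are equal in $G$.

Let $N$ be a torsion free nilpotent normal subgroup of finite index. The group $G$ acts on the rational Lie algebra of $N$. The additive span $\La_0$ of $\log N$ is a $G$-invariant lattice, and some integer multiple of $\La_0$ lies in $\log N$ \cite[Chapter 6]{Segal}. Let $D$ be a common denominator for the coefficients of the Baker--Campbell--Hausdorff (BCH) formula, truncated at the class of $N$. We take a sufficiently divisible multiple $\La\subseteq\log N$ of $\La_0$, so that
\begin{equation}\label{eq:D}
[\La,\La]\subseteq D\La .
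\end{equation}
We identify $\La$ with $\exp\La$. It is then both a Lie ring, additively isomorphic to $\Z^h$, and a normal subgroup of $G$ of finite index $e$.

Square brackets always denote the Lie bracket. Conjugation $g\cdot u=gug^{-1}$ is a Lie ring automorphism of $\La$, and it equals $\exp(\ad g)$ when $g\in\La$. We have $u^j=ju$. Fix an additive basis of $\La$, whose members we call \textbf{basis vectors}. The word length of $u\in\La$ and the size of its coordinates bound each other polynomially.

\subsubsection{}\label{sec:folner}
The letter $\Ga$ always denotes one of the finitely many groups with $\La\le\Ga\le G$. For each of them we fix a finite generating set $S_\Ga$, with $S_G=S$, and we fix transversals for the inclusions among them. Word length with respect to $S_\Ga$ is comparable to $|\cdot|$.

Let $0<\theta<1$. By polynomial growth, every quotient of $\Ga$ contains a ball $F$ of radius $\poly(1/\theta)$ with $|sF\triangle F|\le\theta|F|$ for all $s\in S_\Ga$.

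\subsection{Matrix facts}
We use the Powers--St{\o}rmer inequality \cite{PS}: positive trace class operators satisfy
\begin{equation}\label{eq:PS}
\|x^{1/2}-y^{1/2}\|_2^2\le\|x-y\|_1 .
\end{equation}

\begin{theorem}[Bandeira, Boedihardjo and van Handel]\label{thm:BBH}
Let $A_1,\dots,A_p$ be self-adjoint matrices with $\sum A_j^2=1$. Suppose that $\sum|\Tr(A_jM)|^2\le v^2\|M\|_2^2$ for all matrices $M$. Let $X=\sum\gamma_jA_j$, where the $\gamma_j$ are independent standard real Gaussians. For $t>0$, the expected proportion of eigenvalues of $X$ in $[-t,t]$ is at most $2t(1+v^2t^{-5})$.
\end{theorem}
\begin{proof}
Let $X_{\rm free}=\sum A_j\otimes s_j$, where $(s_j)$ is a free semicircular family with trace $\tau$. Under our hypotheses, \cite[Theorem 2.8]{BBH} states that
\[
\big\|\E(it-X)^{-1}-(\mathrm{id}\otimes\tau)(it-X_{\rm free})^{-1}\big\|\le v^2t^{-5}.
\]
Since $\sum A_j^2=1$, each noncrossing pairing contributes $1$ to the moments of $X_{\rm free}$. So $X_{\rm free}$ has the standard semicircle law, whose Stieltjes transform is bounded by $1$. Take imaginary parts of normalized traces, and use $1_{[-t,t]}(x)\le2t^2/(t^2+x^2)$.
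\end{proof}

\section{The structure of $G$ relative to an ideal}\label{sec:structure}

The induction will pass through quotients of $G$ and of its finite index subgroups, and we need estimates that are uniform over these quotients. In this section we describe the kernels by linear algebra. We then prove the vanishing result that governs the faithful case.

\subsection{Ideals and centers}

\begin{definition}\label{def:ideal}
An \textbf{ideal} is a Lie ideal $I\subseteq\La$ such that $\La/I$ is torsion free. We put
\[
I^+=\{u\in\La:[u,\La]\subseteq I\},\qquad \Delta(I)=\{g\in G:g\cdot u-u\in I\text{ for all }u\in\La\}.
\]
Then $I^+$ is an ideal, and it is strictly larger than $I$ unless $I=\La$. The group $\Delta(I)$ is the kernel of the action of the normalizer $N_G(I)$ on $\La/I$. We call the elements of $N_G(I)\setminus\Delta(I)$ \textbf{outer}.

For an integer $m\geq1$, the pair $(I,m)$ has \textbf{complexity} at most $\kappa$ if $m\le\kappa$ and $I\cap B_\kappa$ spans $I\otimes\Q$.
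\end{definition}

\begin{lemma}\label{lem:algebra}
Let $I$ be an ideal and $m\ge1$. Put $K=mI$, $A=mI^+$ and $\Delta=\Delta(I)$.
\begin{enumerate}
\item $K$ is a normal subgroup of $N_G(I)$, and $uK=u+K$ for all $u\in\La$.
\item $A/K$ is central in $\La/K$, and its group law is addition.
\item $\Delta\cap\La=I^+$, and $\Delta$ commutes with $m\La$ modulo $K$.
\item The map $g\mapsto g^eI$ is a homomorphism $\Delta\to I^+/I$. Its kernel $\Theta(I)$ satisfies $\Theta(I)\cap\La=I$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:D} we have $[\La,K]\subseteq m(D\La\cap I)=DK$. Hence, for $k\in K$, the BCH formula shows that $uk-u$ and $u^{-1}(u+k)$ lie in $K$. This gives (1). Similarly $[\La,A]\subseteq DK$, which gives (2).

An element $g\in\La$ acts trivially on $\La/I$ exactly when the nilpotent operator $\ad g$ vanishes there. For $g\in\Delta$ and $u\in\La$ we have $g\cdot(mu)-mu\in K$. So (3) follows from (1).

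Finally, $I^+/I$ is a torsion free central subgroup of $\Delta/I$ whose index divides $e$. Thus $g\mapsto g^eI$ is a power of the transfer, and (4) follows.
\end{proof}

In particular $q\La$ is a normal subgroup of $G$ of index $eq^h$. Its cosets therefore have representatives of length $\poly(q)$.

\subsection{Complexity}\label{sec:cramer}
Since $h$ is fixed, Cramer's rule gives the following facts about a pair $(I,m)$ of complexity at most $\kappa$.
\begin{enumerate}
\item[(C1)] $I$ is the common kernel of integer linear forms with coefficients of size $\poly(\kappa)$.
\item[(C2)] $I^+$ has an additive basis of elements of length $\poly(\kappa)$, part of which is a basis of $I$. The coordinates of $u\in I^+$ in this basis have size $\poly(\kappa,|u|)$.
\item[(C3)] Let $B\le\La$ be the additive span of some elements of length at most $r$, and suppose that $I'=\Q B\cap\La$ is an ideal. Then $m'I'\subseteq B$ for some $m'$ such that $(I',m')$ has complexity $\poly(r)$. Moreover each $b\in m'I'$ is an integer combination of at most $h$ of the given elements, with coefficients of size $\poly(r,|b|)$.
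\end{enumerate}
For (C3), choose a maximal linearly independent subfamily and let $m'$ be the index of its span in $I'$. Note also that $g\cdot I$ depends only on the coset $g\La$. So $(g\cdot I,m)$ has complexity at most $\kappa+C$.

\begin{lemma}\label{lem:separate}
Let $(I,m)$ have complexity at most $\kappa$, and let $r\ge1$. There is a $q_0\le\poly(\kappa,r)$ such that, for all $q\ge q_0$,
\[
B_r\cap\big(\Delta(I)\,q\La\big)\subseteq\Delta(I)\quad\text{and}\quad B_r\cap\big(\Theta(I)\,q\La\big)\subseteq\Theta(I).
\]
\end{lemma}
\begin{proof}
By (C1), an element $u\in I+q\La$ lies in $I$ once $q>\poly(\kappa,|u|)$. Let $g\in B_r\cap\Delta(I)\,q\La$. Since $q\La$ acts trivially on $\La/q\La$, we have $g\cdot u-u\in I+q\La$ for each basis vector $u$. These elements have length $\poly(r)$, so they lie in $I$, and $g\in\Delta(I)$. If also $g\in\Theta(I)\,q\La$, then $g^e\in I+q\La$. Hence $g^e\in I$ and $g\in\Theta(I)$.
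\end{proof}

\subsection{Outer elements}
The next result is a finite scale form of Howe's theorem \cite{Howe} that faithful extreme traces of torsion free nilpotent groups vanish off the center. The use of almost orthogonal conjugates follows Bekka \cite{Bekka}.

\begin{proposition}\label{prop:outer}
For each $r\ge1$ there is an $R$ with $r\le R\le\poly(r)$ and the following property. Let $\Ga$ normalize an ideal $I$. Let $\phi$ be a positive definite function on $\Ga$ with $\phi(1)\le1$, and suppose that
\begin{enumerate}
\item $|\phi(ugu^{-1})-\phi(g)|\le1/R$ for all $u\in\La\cap B_R$ and $g\in\Ga$;
\item $|\phi(u)|\le1/R$ for all $u\in(I^+\setminus I)\cap B_R$.
\end{enumerate}
Then $|\phi(g)|\le1/r$ for all $g\in(\Ga\setminus\Delta(I))\cap B_r$.
\end{proposition}
\begin{proof}
Put $I_0=I$ and $I_{k+1}=I_k^+$, so that $I_h=\La$. Let $g\in(\Ga\setminus\Delta(I_k))\cap B_r$. Choose a basis vector $u$ with $g^{-1}\cdot u-u\notin I_k$, and set $g_j=u^jgu^{-j}$ for $1\le j\le n$.

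For $i\ne j$, the element $g_i^{-1}g_j$ is $\La$-conjugate to $(g^{-1}\cdot u^{j-i})u^{i-j}$. By Lemma \ref{lem:algebra}(1) it lies in $\La\setminus I_k$. It lies in $I_{k+1}$ if $g\in\Delta(I_{k+1})$. Its length is at most $2r+Cn$. Apply the Cauchy--Schwarz inequality to $\frac1n\sum g_j$ in the GNS representation of $\phi$. If $R\ge Cn$, this gives
\begin{equation}\label{eq:bessel}
|\phi(g)|\le\frac1R+\Big(\frac1n+\max_{i\ne j}|\phi(g_i^{-1}g_j)|\Big)^{1/2}.
\end{equation}

Take $n=\lceil9r^2\rceil$. Elements of $I_{k+2}\setminus I_{k+1}$ lie in $\Delta(I_{k+1})\setminus\Delta(I_k)$. So by \eqref{eq:bessel}, the bound $|\phi|\le1/r$ on $(I_{k+2}\setminus I_{k+1})\cap B_r$ follows from the bound $|\phi|\le1/r'$ on $(I_{k+1}\setminus I_k)\cap B_{r'}$, where $r'=Cr^2$. We start from (2) and use this at most $h$ times. For any $r'$ we obtain $|\phi|\le1/r'$ on $(\La\setminus I)\cap B_{r'}$, provided that $R\geq\poly(r')$. One more application of \eqref{eq:bessel}, with $k=0$, finishes the proof.
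\end{proof}

\section{Polynomial permutation stability of virtually nilpotent groups}\label{sec:perm}

We first correct almost invariant subsets of true actions (Proposition \ref{prop:permmain}). We then show that an approximate action breaks into pieces of this kind.

Let the free group on $S$ act on a set $X$, and let $Y\subseteq X$ be finite. Put
\begin{align*}
\partial Y&=\#\{(s,y)\in S\times Y:sy\notin Y\},\\
\cost(Y)&=\min_\sigma\#\{(s,y)\in S\times Y:\sigma(s)y\ne sy\},
\end{align*}
where $\sigma$ runs over the actions of $G$ on $Y$. Both numbers depend only on the labelled graph induced on $Y$. For disjoint subsets $Y_j\subseteq Y$ we have
\begin{equation}\label{eq:subadd}
\cost(Y)\le\sum_j\cost(Y_j)+|S|\,\Big|Y\setminus\bigcup_jY_j\Big| .
\end{equation}
If $X$ is a $G$-set, then $|gY\triangle Y|\le2|g|\,\partial Y$.

For $0<\theta<1$, fix an integer $r(\theta)\le\poly(1/\theta)$ with $(1+\theta)^{r(\theta)}>|B_{r(\theta)}|$. The first lemma is the usual ball growing argument \cite{Awerbuch}.

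\begin{lemma}\label{lem:carve}
Let $r=r(\theta)$ and $Y_0\subseteq Y$. Suppose that the $r$-ball in $X$ about each point of $Y_0$ has at most $|B_r|$ elements. Then $Y_0$ is covered by disjoint sets $Y_j\subseteq Y$, each contained in the $r$-ball about a point of $Y_0$, such that $\sum\partial Y_j\le\partial Y+2|S|\theta|Y|$.
\end{lemma}
\begin{proof}
Let $Y'$ be the part of $Y$ not yet used, and choose $y\in Y'\cap Y_0$. Let $D_i$ be the intersection of $Y'$ with the $i$-ball about $y$. For some $i<r$ we have $|D_{i+1}|\le(1+\theta)|D_i|$. At most $2|S|\theta|D_i|$ edges join $D_i$ to the rest of $Y'$. Take $D_i$ as the next set, and repeat.
\end{proof}

\begin{lemma}\label{lem:tile}
Let $r=r(\theta)$. Let $p:X\to Z$ be a map of $G$-sets that is injective on every ball of radius $r+1$, where $Z$ is finite and transitive. Then every finite $Y\subseteq X$ satisfies
\[
\cost(Y)\le C\theta|Y|+\poly(|Z|,r)\,\partial Y .
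\]
\end{lemma}
\begin{proof}
By Lemma \ref{lem:carve}, partition $Z$ into sets $Z_j\subseteq B_rz_j$ with $\sum\partial Z_j\le C\theta|Z|$. The numbers $|Y\cap p^{-1}(z)|$ at adjacent points $z$ differ by at most $\partial Y$. So each of them is at least $|Y|/|Z|-|Z|\,\partial Y$. At most $2r|B_r|\,\partial Y$ points $y\in Y$ fail to satisfy $B_ry\subseteq Y$. Hence there is an integer $n\ge0$ with
\[
n\ge|Y|/|Z|-\poly(|Z|,r)\,\partial Y
\]
such that each $z_j$ has distinct preimages $y_{j,1},\dots,y_{j,n}$ whose $r$-balls lie in $Y$.

Define $\iota:Z\times\{1,\dots,n\}\to Y$ by $\iota(gz_j,i)=gy_{j,i}$, for $g\in B_r$ with $gz_j\in Z_j$. The hypothesis on $p$ shows that $\iota$ is well defined, and that it respects each edge inside a set $Z_j$. It is injective, since $p\iota(z,i)=z$ and the $y_{j,i}$ are distinct. Transport the action on $Z\times\{1,\dots,n\}$ to the image of $\iota$, and let $G$ fix the rest of $Y$. This costs at most $n\sum\partial Z_j+|S|(|Y|-n|Z|)$.
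\end{proof}

\begin{proposition}\label{prop:permmain}
Let $(I,m)$ have complexity at most $\kappa$. Let $X$ be a transitive $G$-set in which $mI$ fixes some point. Then for all $0<\eps<1$ and all finite $Y\subseteq X$,
\[
\cost(Y)\le\eps|Y|+\poly(\kappa,1/\eps)\,\partial Y .
\]
\end{proposition}
\begin{proof}
We use induction on $h-\rank I$. Since $\cost(Y)\le|S||Y|$, we may assume that $\partial Y\le\delta|Y|$ for a $\delta=1/\poly(\kappa,1/\eps)$ of our choice. Write $X=G/H$ with $mI\le H$. Let $R\le\poly(\kappa,1/\eps)$ be a number to be specified below.

\medskip\noindent\textbf{Unfaithful case:}
Suppose first that some $g\in H$ has $g\cdot I\ne I$. By Lemma \ref{lem:algebra}(1), $H$ contains the additive group $mI+m(g\cdot I)$. By (C3) it contains $m'I'$, where $I'$ is an ideal of larger rank and $(I',m')$ has complexity $\poly(\kappa)$. So the induction hypothesis applies.

We may therefore assume that $H$ normalizes $I$. Then $I_x=g\cdot I$ is well defined for $x=gH$. The stabilizer $G_x$ contains $mI_x$ and normalizes $I_x$. Suppose that some $x$ is fixed by an element $u\in(I_x^+\setminus I_x)\cap B_R$. Then $G_x$ contains $\Z u+mI_x$. Every additive subgroup between $I_x$ and $I_x^+$ is a Lie ideal. So (C3) again provides an ideal of larger rank, now with complexity $\poly(\kappa,R)$, and induction applies.

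\medskip\noindent\textbf{Faithful case:}
Now suppose that there is no such pair $x,u$. This includes the base case $I=\La$. Put $H_0=H\cap\Theta(I)$ and $\tilde X=G/H_0$. A point of $\tilde X$ lying over $x\in X$ has stabilizer $H_x=G_x\cap\Theta(I_x)$, and $mI_x\le H_x$.

We first correct subsets of $\tilde X$. Let $\theta=\eps/C$. Let $q\le\poly(\kappa,1/\eps)$ be a multiple of $m$ for which Lemma \ref{lem:separate} applies to all conjugates of $I$, with radius $2r(\theta)+2$. Suppose that $g\in H_x\,q\La$ has length at most $2r(\theta)+2$, and write $g=g_0u$ with $g_0\in H_x$ and $u\in q\La$. Then $g\in\Theta(I_x)$, so
\[
u\in\Theta(I_x)\cap q\La=qI_x\subseteq H_x .
\]
Thus $g\in H_x$. This shows that $\tilde X\to G/(H_0\,q\La)$ satisfies the hypothesis of Lemma \ref{lem:tile}. So there is an $M\le\poly(\kappa,1/\eps)$ such that
\begin{equation}\label{eq:cover}
\cost(\tilde Y)\le\tfrac\eps4|\tilde Y|+M\,\partial\tilde Y\qquad\text{for all finite }\tilde Y\subseteq\tilde X .
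\end{equation}

Let $\theta'=\eps/(CM)$ and $r=2r(\theta')+2$. Call $y\in Y$ \emph{regular} if $G_y\cap B_r\subseteq\Theta(I_y)$. We claim that, for suitable $R$ and $\delta$, at most $\eps|Y|/(4|S|)$ points of $Y$ are not regular.

Fix one of the at most $e$ conjugates $I_1$ of $I$. For $g\in N_G(I_1)$ put
\[
\phi(g)=\frac1{|Y|}\#\{y\in Y:I_y=I_1,\ gy=y\}.
\]
This function is positive definite, and it vanishes on $(I_1^+\setminus I_1)\cap B_R$. For $u\in\La$ we have $|\phi(ugu^{-1})-\phi(g)|\le2|u|\delta$. By Proposition \ref{prop:outer}, we can choose $R\ge er$ and $1/\delta$ of size $\poly(\kappa,1/\eps)$ so that $\phi(g)\le\eps/(4e|S||B_r|)$ for all outer $g\in B_r$. If instead $g\in B_r$ lies in $\Delta(I_1)\setminus\Theta(I_1)$, then $g^e\in(I_1^+\setminus I_1)\cap B_R$, and so $\phi(g)=0$. Summing over $g\in B_r$ and over $I_1$ proves the claim.

Apply Lemma \ref{lem:carve} with the parameter $\theta'$, taking $Y_0$ to be the set of regular points. The map $\tilde X\to X$ is injective on the ball of radius $r(\theta')+1$ about any point lying over a regular point. So each $Y_j$ is isomorphic, as a labelled graph, to a subset of $\tilde X$. By \eqref{eq:subadd} and \eqref{eq:cover},
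\[
\cost(Y)\le\tfrac\eps4|Y|+M\big(\partial Y+2|S|\theta'|Y|\big)+\tfrac\eps4|Y|\le\eps|Y|+M\,\partial Y.\qedhere
\]
\end{proof}

To pass to approximate actions we need a uniform bound on the distortion of subgroups. For nilpotent groups such bounds appear in \cite{MMNV}.

\begin{lemma}\label{lem:distortion}
Let $T\subseteq B_r$. Every element of $\langle T\rangle\cap B_r$ is a product of $\poly(r)$ elements of $T\cup T^{-1}$.
\end{lemma}
\begin{proof}
Put $H=\langle T\rangle$. Call an element \emph{short} if it is a product of $\poly(r)$ elements of $T\cup T^{-1}$. Fix a central series of ideals $\La=L_0\supset\dots\supset L_h=0$, and homomorphisms $\lambda_i:L_i\to\Z$ with kernels $L_{i+1}$. Then $|\lambda_i(u)|\le\poly(|u|)$. Put $H_i=H\cap L_i$.

The subgroup $H_0$ has index at most $e$ in $H$. So it has a short transversal and short Schreier generators. Suppose that $H_i$ is generated by short elements. There are at most $\poly(r)$ of them. If $\lambda_i(H_i)=0$, put $t_i=1$ and note that $H_{i+1}=H_i$. Otherwise B\'ezout's identity gives a short $t_i\in H_i$ such that $\lambda_i(t_i)$ generates $\lambda_i(H_i)$. Multiply each generator by a power of $t_i$ to move it into $L_{i+1}$. Take the resulting elements together with their iterated commutators with $t_i$, of depth at most $h$. They are short, and they generate a subgroup $U\le H_{i+1}$ normalized by $t_i$. Since $H_i=U\langle t_i\rangle$, we get $U=H_{i+1}$.

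Now any $g\in H\cap B_r$ can be written as $t\,t_0^{n_0}\cdots t_{h-1}^{n_{h-1}}$, with $t$ in the transversal. Computing the $n_i$ one after another shows that they have size $\poly(r)$.
\end{proof}

\begin{theorem}\label{thm:perm}
Every finitely generated virtually nilpotent group is polynomially permutation stable.
\end{theorem}
\begin{proof}
Let $f:S\to\Sym(X)$ with $X$ finite, and let $0<\eps<1$. Let $M\le\poly(1/\eps)$, with $M\geq1$, bound the coefficient of $\partial Y$ in Proposition \ref{prop:permmain} for $(I,m)=(0,1)$. Put $\theta=\eps/(2M)$ and $r=r(\theta)$.

For $L\geq 2r+2$, call $x\in X$ \emph{good} if $f(w)x=f(w')x$ for all words $w,w'$ of length at most $L$ that are equal in $G$. Choose geodesic words $w_g$. A point $x$ is good as soon as $f(sw_g)x=f(w_{sg})x$ for all $g\in B_L$ and $s\in S\cup S^{-1}$. So by \eqref{eq:dehn}, at most $\poly(L)\df(f)|X|$ points are not good.

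Let $x$ be good, and put $T=\{g\in B_{2r+2}:f(w_g)x=x\}$ and $H=\langle T\rangle$. By Lemma \ref{lem:distortion}, a suitable $L\le\poly(r)$ ensures that $H\cap B_{2r+2}=T$. Then $f(w_g)x\mapsto gH$ identifies the labelled $r$-ball about $x$ with the $r$-ball about $H$ in $G/H$.

Apply Lemma \ref{lem:carve} to $Y=X$ and the set of good points. Each $Y_j$ is isomorphic to a subset of a transitive $G$-set. Proposition \ref{prop:permmain} and \eqref{eq:subadd} give
\[
\cost(X)\le\big(\eps+2|S|M\theta+\poly(1/\eps)\df(f)\big)|X| .
\]
Hence $\dist(f)\le C\eps+\poly(1/\eps)\df(f)$.
\end{proof}

\section{Representations with nearly the same trace}\label{sec:match}

In this section we set up the unitary analogues of $\partial Y$ and $\cost(Y)$. We then prove the result that replaces Lemma \ref{lem:tile}.

Let $\rho$ be a representation of the free group on $S_\Ga$ on a Hilbert space $\mh$. Let $P$ be a projection of finite rank $d$. Put
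\[
\partial P=\sum_{s\in S_\Ga}\|(1-P)\rho(s)P\|_2^2,\qquad \cost(P)=\inf_\sigma\sum_{s\in S_\Ga}\|\rho(s)P-\sigma(s)\|_2^2 .
\]
Here $\sigma$ runs over the representations of $\Ga$ on $P\mh$, extended by zero on $(1-P)\mh$. Both numbers are at most $Cd$.

If $\rho$ is a representation of $\Ga$ and $d\geq1$, we also put $\phi_P(g)=\frac1d\Tr(P\rho(g))$. This function is positive definite. We have
\begin{equation}\label{eq:comm}
\|\rho(g)P\rho(g)^*-P\|_2\le C|g|\sqrt{\partial P},\qquad \|\rho(g)P\rho(g)^*-P\|_1\le C|g|\sqrt{d\,\partial P},
\end{equation}
and hence
\begin{equation}\label{eq:tracial}
|\phi_P(ugu^{-1})-\phi_P(g)|\le C|u|\sqrt{\partial P/d}\qquad\text{for all }u,g\in\Ga .
\end{equation}

\begin{lemma}\label{lem:perturb}
If $Q$ is a projection with $\rank Q\le\rank P$, then
\[
\cost(P)\le C\big(\cost(Q)+\|P-Q\|_2^2\big).
\]
\end{lemma}
\begin{proof}
Write $PQ=W|PQ|$, where $W^*W=Q$ and $WW^*\le P$. Then
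\[
\|W-Q\|_2^2=2\Tr(Q-|PQ|)\le2\Tr(Q-QPQ)\le2\|P-Q\|_2^2 .
\]
Also $\rank(P-WW^*)=\Tr(P-Q)\le\|P-Q\|_2^2$. Given a representation $\sigma$ on $Q\mh$, use $W\sigma W^*+(P-WW^*)$ on $P\mh$.
\end{proof}

\begin{lemma}\label{lem:dilate}
For $0<\theta<1$ there is an $L\le\poly(1/\theta)$ with the following property. Let $K$ be a normal subgroup of $\Ga$. Suppose that $\|(\rho(w)-\rho(w'))P\|_2^2\le\theta d$ for all words $w,w'$ of length at most $L$ that are equal in $\Ga/K$. Then there are a representation of $\Ga$ that is trivial on $K$, and a projection $P'$ of rank $d$ on its space, such that
\[
\partial P'\le C(\partial P+\theta d),\qquad \cost(P)\le C(\cost(P')+\theta d).
\]
\end{lemma}
\begin{proof}
Take $F\subseteq\Ga/K$ as in Section \ref{sec:folner}, and choose geodesic words $w_x$ for $x\in F$. Define an isometry $V:\mh\to\ell^2(\Ga/K)\otimes\mh$ by
\[
V\xi=|F|^{-1/2}\sum_{x\in F}\delta_x\otimes\rho(w_x^{-1})\xi .
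\]
Let $\lambda$ be the regular representation of $\Ga/K$ on the first factor. When $x,sx\in F$, the words $w_x^{-1}$ and $w_{sx}^{-1}s$ are equal in $\Ga/K$. Hence $\|(\lambda(s)V-V\rho(s))P\|_2^2\le2\theta d$ for $s\in S_\Ga$. Both inequalities follow with $P'=VPV^*$.
\end{proof}

The first two steps of the next proof show that $\rho$ and $\sigma$ are related in the sense of Haagerup \cite{Haagerup}. He converts such a relation into a unitary by an ultrapower argument. We use the large multiplicity of $\sigma$ instead.

\begin{proposition}\label{prop:match}
For $0<\eps<1$ there is an $r\le\poly(1/\eps)$ with the following property. Let $\rho$ be a representation of $\Ga$, let $P$ have rank $d$, and let $\sigma$ be a representation of $\Ga$ on $\C^k$. Suppose that
\[
\partial P\le d/r,\qquad d\ge rk^2,\qquad \big|\phi_P(g)-\tfrac1k\Tr\sigma(g)\big|\le1/r\quad\text{for all }g\in\Ga\cap B_r .
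\]
Then $\cost(P)\le\eps d$.
\end{proposition}
\begin{proof}
We may shrink $P$ by fewer than $k$ dimensions. This changes $\partial P/d$ and $\phi_P$ by at most $C/r$, and Lemma \ref{lem:perturb} controls the change in cost. So we assume that $d=kn$. We may also assume that $\mh$ is infinite dimensional. Let $0<\theta<1$, and take $F\subseteq\Ga$ as in Section \ref{sec:folner}. We show that $\cost(P)\le C\theta^{1/12}d$ for a suitable $r\le\poly(1/\theta)$.

\medskip\noindent\textbf{Step 1: an approximate coupling.}
Let $\mh_1=\mh\otimes\overline\mh$ and $\mh_2=\C^k\otimes\overline{\C^k}$ be the spaces of Hilbert--Schmidt operators. The group $\Ga$ acts on them by left multiplication through $\rho$ and $\sigma$. Define $V_i:\ell^2(\Ga)\to\mh_i$ by
\[
V_1\delta_g=(d|F|)^{-1/2}\rho(g)P,\qquad V_2\delta_g=(k|F|)^{-1/2}\sigma(g)\qquad(g\in F),
\]
and $V_i\delta_g=0$ for $g\notin F$. Then $\|V_i\|_2=1$. For $s\in S_\Ga$, the operator $V_i$ intertwines the regular representation $\lambda(s)$ with the action of $s$ on $\mh_i$, up to $\theta^{1/2}$ in $\|\cdot\|_2$.

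The entries of $V_1^*V_1$ and $V_2^*V_2$ are values of $\phi_P$ and $\frac1k\Tr\sigma$ on $F^{-1}F$, divided by $|F|$. By \eqref{eq:PS} and \eqref{eq:comm}, we can choose $r$ so that
\[
\big\||V_1|-|V_2|\big\|_2^2\le\theta,\qquad \|\rho(g)P\rho(g)^*-P\|_1\le\theta d\quad(g\in F).
\]
Write $V_i=U_i|V_i|$, with $U_1$ chosen to be isometric on $\ell^2(F)$. Put
\[
V_1'=U_1|V_2|,\qquad W=\begin{pmatrix}V_1'\\V_2\end{pmatrix},\qquad \Omega=U_1|V_2|U_2^* .
\]
Then $\|V_1'-V_1\|_2\le\theta^{1/2}$. So conjugation by $\rho(s)\oplus\sigma(s)$ moves $WW^*$ by at most $C\theta^{1/2}$ in trace norm. The upper right block of $(WW^*)^{1/2}$ is $\Omega/\sqrt2$. By \eqref{eq:PS},
\[
\|\rho(s)\Omega-\Omega\sigma(s)\|_2^2\le C\theta^{1/2}.
\]
Moreover $\Omega\Omega^*=V_1'V_1'^*$ and $\Omega^*\Omega=V_2V_2^*$.

Let $b_j:\C^k\to\mh$ be the matrix entries of $\Omega$ with respect to orthonormal bases of the second tensor factors. The partial traces of $V_1V_1^*$ and $V_2V_2^*$ over those factors are $(d|F|)^{-1}\sum_{g\in F}\rho(g)P\rho(g)^*$ and $1/k$. Therefore
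\begin{equation}\label{eq:energy}
\sum_j\|\rho(s)b_j-b_j\sigma(s)\|_2^2\le C\theta^{1/2}\qquad(s\in S_\Ga),
\end{equation}
and $\sum b_j^*b_j=1/k$ and $\|\sum b_jb_j^*-P/d\|_1\le C\theta^{1/2}$.

\medskip\noindent\textbf{Step 2: exact marginals.}
Put $x=\sum Pb_jb_j^*P$, and let $y=\min(1,(dx)^{-1/2})$, computed on $P\mh$. Replace each $b_j$ by $yPb_j$. The sum of the squared $\|\cdot\|_2$-norms of the changes is at most
\[
\Tr\Big((1-P)\sum b_jb_j^*\Big)+\Tr(x-P/d)_+\le C\theta^{1/2},
\]
so \eqref{eq:energy} still holds. The operators $\alpha=P/d-\sum b_jb_j^*$ and $\beta=1/k-\sum b_j^*b_j$ are now positive. They have the same trace $t_0=\Tr(P/d-x)_+\le C\theta^{1/2}$.

If $t_0>0$, adjoin the operators $t_0^{-1/2}\alpha^{1/2}e_{il}\beta^{1/2}$, where the $e_{il}$ are matrix units from $\C^k$ to $P\mh$. Their squared norms sum to $t_0$. We now have operators $b_j:\C^k\to P\mh$ that satisfy \eqref{eq:energy} and
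\begin{equation}\label{eq:marginals}
\sum_jb_jb_j^*=P/d,\qquad \sum_jb_j^*b_j=1/k .
\end{equation}
These sums depend only on the positive operator $\sum_j\langle\,\cdot\,,b_j\rangle b_j$ on a finite dimensional space. So we may assume that the family is finite.

\medskip\noindent\textbf{Step 3: a random intertwiner.}
Let $\gamma_{jl}$ be independent standard real Gaussians. Define $\Xi:\C^k\otimes\C^n\to P\mh$ by
\[
\Xi=\sqrt k\sum_j\sum_{l=1}^n\gamma_{jl}\,b_j\otimes e_l^* ,
\]
and put $\sigma'=\sigma\otimes1_n$. By \eqref{eq:marginals} we have $\E\,\Xi\Xi^*=P$ and $\E\,\Xi^*\Xi=1$. By \eqref{eq:energy} we have $\E\|\rho(s)\Xi-\Xi\sigma'(s)\|_2^2\le C\theta^{1/2}d$.

For any $M:\C^k\to P\mh$,
\[
\sum_j|\Tr(b_j^*M)|^2\le k\sum_j\|b_j^*M\|_2^2=\frac kd\|M\|_2^2 .
\]
So Theorem \ref{thm:BBH} applies to the self-adjoint matrix with off-diagonal blocks $\Xi$ and $\Xi^*$, with $v^2=2k^2/d\le C/r$. Put $t=\theta^{1/12}$ and assume that $r\ge Ct^{-5}$. By Markov's inequality there is an outcome $\Xi$ with at most $Ctd$ singular values below $t$ such that
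\[
\|\Xi\|_2^2\le Cd,\qquad \|\rho(s)\Xi-\Xi\sigma'(s)\|_2^2\le C\theta^{1/2}d\quad(s\in S_\Ga).
\]

Write $\Xi=U|\Xi|$ with $U:\C^k\otimes\C^n\to P\mh$ unitary. We have $\|\sigma'(s)^*\Xi^*\Xi\sigma'(s)-\Xi^*\Xi\|_1\le C\theta^{1/4}d$. So \eqref{eq:PS} gives $\||\Xi|\sigma'(s)-\sigma'(s)|\Xi|\|_2^2\le C\theta^{1/4}d$. Now
\[
(\rho(s)U-U\sigma'(s))|\Xi|=\rho(s)\Xi-\Xi\sigma'(s)+U\big(|\Xi|\sigma'(s)-\sigma'(s)|\Xi|\big).
\]
Splitting the spectrum of $|\Xi|$ at $t$, we obtain
\[
\|\rho(s)U-U\sigma'(s)\|_2^2\le C(t^{-2}\theta^{1/4}+t)d\le C\theta^{1/12}d .
\]
The representation $U\sigma'U^*$ therefore has the required cost.
\end{proof}

\section{Polynomial Hilbert--Schmidt stability of virtually nilpotent groups}\label{sec:HS}

We now carry out the induction on Hirsch length. Lemma \ref{lem:fiber} plays the part of the continuous field decomposition in \cite{EGM}, and Lemma \ref{lem:faithful} treats the faithful fibers. The following notation is used throughout.

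\begin{definition}\label{def:setup}
Let $(I,m)$ have complexity at most $\kappa$, and let $\Ga$ normalize $I$. Put $K=mI$, $A=mI^+$ and $\Delta=\Delta(I)\cap\Ga$. Let $\rho$ be a representation of $\Ga$ that is trivial on $K$, and let $P$ be a projection of finite rank $d$.

By (C2), choose elements $u_1,\dots,u_\ell$ of length $\poly(\kappa)$ that form a basis of $I^+/I$. Then the elements $a_l=mu_l$ form a basis of $A/K$. We say that $\rho$ is \textbf{$\eta$-scalar} if each $\rho(a_l)$ is within $\eta$, in operator norm, of a scalar of modulus one. In that case every $\rho(a)$ with $a\in A$ is within $\poly(\kappa,|a|)\eta$ of such a scalar.

For $g\in\Delta$, let $v_l(g)$ be the $l$th coordinate of $g^eI$, divided by $em$. By Lemma \ref{lem:algebra}(4) and (C2), each $v_l:\Delta\to\R$ is a homomorphism that vanishes on $K$, and
\[
v_l(a_{l'})=\delta_{ll'},\qquad |v_l(g)|\le\poly(\kappa,|g|).
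\]
\end{definition}

\begin{lemma}\label{lem:finite}
If $I=\La$, then $\cost(P)\le\poly(\kappa)\,\partial P$.
\end{lemma}
\begin{proof}
The group $\Ga/K$ has order $\poly(\kappa)$. Let $\bar P$ be the average of the conjugates of $P$. By \eqref{eq:comm}, $\|\bar P-P\|_2^2\le\poly(\kappa)\,\partial P$. The invariant projection $Q_1=1_{[1/2,1]}(\bar P)$ is a nearest projection to $\bar P$, so $\|Q_1-P\|_2\le2\|\bar P-P\|_2$.

The rank of $Q_1$ exceeds $d$ by at most $\|Q_1-P\|_2^2$. Remove at most that many irreducible summ, each of dimension at most $|\Ga/K|$. We obtain an invariant projection $Q$ with $\rank Q\le d$ and $\|Q-P\|_2^2\le\poly(\kappa)\,\partial P$. Since $\cost(Q)=0$, Lemma \ref{lem:perturb} applies.
\end{proof}

\begin{lemma}\label{lem:fiber}
Let $0<\eta<1$. There are finitely many groups $\La\le\Ga_\omega\le\Ga$, together with $\eta$-scalar subrepresentations of $\rho|_{\Ga_\omega}$ and projections $Q_\omega$ on their spaces, such that
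\[
\sum\rank Q_\omega\le d,\qquad\sum\partial Q_\omega\le\beta,\qquad\cost(P)\le C\sum\cost(Q_\omega)+\beta .
\]
Here $\beta\le\poly(\kappa,1/\eta)\sqrt{d\,\partial P}$, and $\partial Q_\omega$ and $\cost(Q_\omega)$ are computed for $\Ga_\omega$.
\end{lemma}
\begin{proof}
Let $\Sigma\subseteq A/K$ be the set of $\Ga$-conjugates of the $a_l$. It has at most $eh$ elements, with representatives of length $\poly(\kappa)$. Divide the circle into $n=\lceil2\pi/\eta\rceil$ equal arcs, rotated uniformly at random. Partition the dual group of $A/K$ into cells $\omega$, according to which arcs contain the values $\chi(a)$ for $a\in\Sigma$. The group $\Ga/\La$ permutes the cells. Let $E_\omega$ be the corresponding spectral projections of $\rho|_A$, and put $P_1=\sum E_\omega PE_\omega$.

Let $\nu$ be the spectral measure of the Hilbert--Schmidt operator $P$ for the commuting left and right multiplications by $\rho(A)$. It has mass $d$, and
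\[
\int|\chi(a)-\chi'(a)|^2\,d\nu(\chi,\chi')=\|\rho(a)P-P\rho(a)\|_2^2 .
\]
The number $\|P-P_1\|_2^2$ is the $\nu$-measure of the pairs that lie in different cells. A given pair is separated with probability at most $Cn\sum_{a\in\Sigma}|\chi(a)-\chi'(a)|$. By the Cauchy--Schwarz inequality and \eqref{eq:comm}, some rotation satisfies
\[
\|P-P_1\|_2^2\le\poly(\kappa,1/\eta)\sqrt{d\,\partial P}.
\]

Choose eigenvectors of $P_1$ inside the spaces $E_\omega\mh$, and let $Q_1$ project onto those belonging to the $d$ largest eigenvalues. Then $Q_1$ is a nearest projection of rank $d$ to $P_1$. Hence $\|P-Q_1\|_2\le2\|P-P_1\|_2$, and $\partial Q_1\le C(\partial P+\|P-P_1\|_2^2)$.

From each orbit of cells choose one $\omega$ for which $Q_\omega=Q_1E_\omega$ has least rank. Let $\Ga_\omega$ be its stabilizer. The representation of $\Ga_\omega$ on $E_\omega\mh$ is $\eta$-scalar. Summing over the chosen cells and our fixed transversals, put
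\[
Q=\sum_\omega\sum_{t\in\Ga/\Ga_\omega}\rho(t)Q_\omega\rho(t)^* .
\]
Then $\rank Q\le d$. The $E_\omega$ are orthogonal, and only boundedly many group elements are involved. So both $\|Q-Q_1\|_2^2$ and $\sum\partial Q_\omega$ are at most $C\,\partial Q_1$.

Representations $\sigma_\omega$ of $\Ga_\omega$ on $Q_\omega\mh$ induce a representation $\sigma$ of $\Ga$ on $Q\mh$. It is given by
\[
\sigma(g)\rho(t)\xi=\rho(t')\sigma_\omega(t'^{-1}gt)\xi\qquad(\xi\in Q_\omega\mh,\ gt\in t'\Ga_\omega).
\]
For $g\in S_\Ga$ the elements $t'^{-1}gt$ have bounded length. Hence $\cost(Q)\le C\sum\cost(Q_\omega)$. Now apply Lemma \ref{lem:perturb}.
\end{proof}

\begin{lemma}\label{lem:faithful}
Suppose that $I^+\ne\La$ and that $A/K$ is central in $\Ga/K$. For $0<\eps<1$ there is an $r_1\le\poly(\kappa,1/\eps)$ with the following property. If $\rho$ is $1/r_1$-scalar, $\partial P\le d/r_1$, and $|\phi_P|\le1/r_1$ on $(\Ga\setminus\Delta)\cap B_{r_1}$, then $\cost(P)\le\eps d$.
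\end{lemma}
\begin{proof}
Let $r$ be given by Proposition \ref{prop:match}. We construct a representation $\sigma$ to which that proposition applies. We use integers $q\le r_1$ of size $\poly(\kappa,1/\eps)$, choosing $q$ first.

Write $\rho(a_l)=\zeta_l\exp(iT_l)$, where $\zeta_l^q=1$ and $T_l$ is a self-adjoint function of $\rho(a_l)$ with $\|T_l\|\le C/q$. Each $T_l$ commutes with $\rho(\Ga)$. So
\[
\rho'(g)=\rho(g)\exp\Big(-i\sum_lv_l(g)T_l\Big)
\]
is a representation of $\Delta/K$, and $\rho'(a_l)=\zeta_l$. For $g\in\Delta$, let $\psi(g)$ be the average of $\frac1d\Tr(P\rho'(tgt^{-1}))$ over $t\in\Ga/m\La$. This is well defined by Lemma \ref{lem:algebra}(3). The function $\psi$ is positive definite and invariant under conjugation by $\Ga$. It equals $1$ on $qA=\Delta\cap qm\La$. The representatives $t$ can be taken of length $\poly(\kappa)$, so \eqref{eq:tracial} gives
\[
|\psi(g)-\phi_P(g)|\le\poly(\kappa,r)\big(q^{-1}+r_1^{-1/2}\big)\qquad(g\in\Delta\cap B_r).
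\]

Regard $\psi$ as a function on the image of $\Delta$ in the finite group $\bar\Ga=\Ga/qm\La$, and extend it by zero. This gives a normalized trace on $\bar\Ga$. For large enough $q$, Lemma \ref{lem:separate} shows that it vanishes on the image of $(\Ga\setminus\Delta)\cap B_r$. So we can choose $q$, and then $r_1$, such that $|\psi-\phi_P|\le1/(2r)$ on $\Ga\cap B_r$.

Write $\psi=\sum p_j\chi_j/\chi_j(1)$, a convex combination over the irreducible characters of $\bar\Ga$. Put $k=4\lceil r\rceil|\bar\Ga|$. Let $\sigma$ contain $\chi_j$ with multiplicity $\lfloor kp_j/\chi_j(1)\rfloor$, and fill it up to dimension $k$ with trivial summands. At most $|\bar\Ga|$ dimensions have to be filled. Hence $|\frac1k\Tr\sigma-\psi|\le1/(2r)$.

It remains to see that $d\ge rk^2$. Note that $k\le\poly(\kappa,1/\eps)$ does not depend on $r_1$. Let $n=\lceil rk^2\rceil^2$, and choose a basis vector $u\notin I^+$. No nonzero power of $u$ lies in $\Delta$. The operators $d^{-1/2}P\rho(u^j)P$, for $1\le j\le n$, have inner products $\phi_P(u^{j-i})$ up to an error $Cn^2/r_1$. If $r_1\ge Cn^3$, their Gram matrix is strictly diagonally dominant. They are then linearly independent, so $d^2\ge n$.
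\end{proof}

\begin{proposition}\label{prop:HSmain}
In the setting of Definition \ref{def:setup}, for all $0<\eps<1$,
\[
\cost(P)\le\eps d+\poly(\kappa,1/\eps)\,\partial P .
\]
\end{proposition}
\begin{proof}
We use induction on $h-\rank I$. The base case is Lemma \ref{lem:finite}, so let $I\ne\La$. The main point is the following.

\medskip\noindent\emph{Claim.} There is an $\eta\ge1/\poly(\kappa,1/\eps)$, valid for every $\Ga$ that normalizes $I$, such that $\cost(P)\le\eps d$ whenever $\rho$ is $\eta$-scalar and $\partial P\le\eta^2d$.
\medskip

Let $r_1$ be given by Lemma \ref{lem:faithful}, and let $R_1$ be given by Proposition \ref{prop:outer} for $r_1$. Choose $R\le\poly(\kappa,1/\eps)$ so that $B_R$ contains
\begin{itemize}
\item the elements $a_l$ and $sa_ls^{-1}a_l^{-1}$, for $s\in S_\Ga$;
\item the elements $g^{-1}u^mgu^{-m}$, for $g\in B_{R_1}$ and basis vectors $u$.
\end{itemize}
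We choose a threshold $\eta'\geq1/\poly(\kappa,1/\eps)$ in the first case below. Afterwards we choose $\eta$ smaller than $\eta'/2$ by a polynomial factor.

\medskip\noindent\textbf{Unfaithful case:}
Suppose that $\|\rho(a)-1\|\le\eta'$ for some $a\in(A\setminus K)\cap B_R$. The same bound holds for all $\Ga$-conjugates of $a$. Let $B$ be the additive span of $K$ and these conjugates, and put $I'=\Q B\cap\La$. Since $I\subsetneq I'\subseteq I^+$, this is an ideal of larger rank, and $\Ga$ normalizes it. By (C3) there is a pair $(I',m')$ of complexity $\poly(\kappa,R)$ such that
\[
\|\rho(b)-1\|\le\poly(\kappa,R,|b|)\,\eta'\qquad\text{for all }b\in K'=m'I' .
\]
Apply the induction hypothesis to $(I',m')$ with $\eps/C$ in place of $\eps$. Let $M\le\poly(\kappa,1/\eps)$, with $M\geq1$, bound the resulting coefficient, and put $\theta=\eps/(CM)$. For a suitable $\eta'$, the hypothesis of Lemma \ref{lem:dilate} holds for $K'$ and $\theta$. If also $\eta^2\le\theta$, that lemma and the induction hypothesis give $\cost(P)\le\eps d$.

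\medskip\noindent\textbf{Faithful case:}
Suppose that $\|\rho(a)-1\|>\eta'$ for all $a\in(A\setminus K)\cap B_R$. Since $\rho$ is $\eta$-scalar, $\|\rho(sa_ls^{-1}a_l^{-1})-1\|\le2\eta\leq\eta'$. So these commutators lie in $K$, and $A/K$ is central in $\Ga/K$.

If $I^+=\La$, it follows that $\Ga=\Delta$. Multiply $\rho$ by the character $g\mapsto\exp(itv_1(g))$, with $t\in\R$ chosen so that $\rho(a_1)$ is moved to within $\eta$ of $1$. This changes neither $\partial P$ nor $\cost(P)$, and it returns us to the unfaithful case.

So suppose that $I^+\ne\La$. Let $g\in\Ga\cap B_{R_1}$ act trivially on $\La/I^+$ but not on $\La/I$. Choose a basis vector $u$ with $g^{-1}\cdot u-u\in I^+\setminus I$. By Lemma \ref{lem:algebra}(1), the element $w=g^{-1}u^mgu^{-m}$ lies in $(A\setminus K)\cap B_R$. The operator $\rho(w)$ is within $\poly(\kappa,R)\eta$ of a scalar $\zeta$, and for small $\eta$ we have $|\zeta-1|\ge\eta'/2$. Since $u^mgu^{-m}=gw$, inequality \eqref{eq:tracial} gives
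\[
|1-\zeta|\,|\phi_P(g)|\le|\phi_P(g)-\phi_P(gw)|+\|\rho(w)-\zeta\|\le\poly(\kappa,R)\,\eta .
\]
So a suitable $\eta$ ensures that $|\phi_P(g)|\le1/R_1$ for all such $g$.

These $g$ include all elements of $(I^{++}\setminus I^+)\cap B_{R_1}$. By \eqref{eq:tracial}, we may therefore apply Proposition \ref{prop:outer} to the ideal $I^+$. It gives $|\phi_P(g)|\le1/r_1$ for all $g\in\Ga\cap B_{r_1}$ that act nontrivially on $\La/I^+$. Altogether $|\phi_P|\le1/r_1$ on $(\Ga\setminus\Delta)\cap B_{r_1}$. Lemma \ref{lem:faithful} now proves the Claim.

\medskip
We always have $\cost(P)\le Cd$. So the Claim gives $\cost(P)\le\eps d+C\eta^{-2}\partial P$ for every $\eta$-scalar representation. For general $\rho$, apply this to the projections $Q_\omega$ of Lemma \ref{lem:fiber}. We get
\[
\cost(P)\le C\eps d+\poly(\kappa,1/\eps)\sqrt{d\,\partial P}\le C\eps d+\poly(\kappa,1/\eps)\,\partial P .
\]
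Finally replace $\eps$ by $\eps/C$.
\end{proof}

\begin{theorem}\label{thm:HS}
Every finitely generated virtually nilpotent group is polynomially Hilbert--Schmidt stable.
\end{theorem}
\begin{proof}
Let $f:S\to U(n)$ and $0<\eps<1$. Regard $f$ as a representation of the free group on $S$, and take $P=1$, so that $\partial P=0$. Let $M\le\poly(1/\eps)$, with $M\ge1$, bound the coefficient in Proposition \ref{prop:HSmain} for $\Ga=G$ and $(I,m)=(0,1)$. Put $\theta=\eps/M$.

By \eqref{eq:dehn}, the hypothesis of Lemma \ref{lem:dilate} holds, with $K$ trivial, once $\df(f)\le1/\poly(1/\eps)$. That lemma and Proposition \ref{prop:HSmain} then give $\cost(P)\le C\eps n$. Hence $\dist(f)\le C\sqrt\eps$.
\end{proof}

\section{Permutation stability of virtually polycyclic groups}\label{sec:poly}

In this section $G$ is virtually polycyclic but not virtually nilpotent. We show that the conclusion of Theorem \ref{thm:perm} fails for $G$. The approximate actions come from deleting one point of a true action, a device due to Becker and Lubotzky \cite{BL}.

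\begin{lemma}\label{lem:quotient}
Some finite index subgroup $G_1\le G$ surjects onto a group $M\rtimes J$, where $M\cong\Z^d$ with $d\ge1$, and where $J$ has a central element $t$ none of whose eigenvalues on $M$ is a root of unity.
\end{lemma}
\begin{proof}
By Mal'cev's theorem \cite[Chapter 2]{Segal}, some finite index subgroup $G_2$ has a nilpotent derived subgroup. Put $Q=G_2/G_2''$. P.~Hall's criterion says that a group with a nilpotent normal subgroup $N$ is nilpotent if its quotient by $N'$ is \cite[5.2.10]{Robinson}. If $Q$ were virtually nilpotent, we could apply this to the preimage of the Fitting subgroup of $Q$. So $Q$ is not virtually nilpotent.

The abelian group $Q/Q'$ acts on $V=Q'\otimes\Q$. Some $t\in Q$ has an eigenvalue on $V$ that is not a root of unity. Otherwise a finite index subgroup of $Q$ would act unipotently on $V$ and trivially on the torsion subgroup of $Q'$, and so would be nilpotent.

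Let $M$ be the image of $Q'$ under the projection onto the sum of the primary components of $t$ that are not cyclotomic. Let $\bar Q$ be the corresponding quotient of $Q$. The conjugacy class of $t$ in $\bar Q$ lies in $Mt$, and $Mt$ consists of $|M/(t-1)M|<\infty$ classes under conjugation by $M$. The stabilizer of the $M$-class of $t$ therefore has finite index in $\bar Q$. This stabilizer is $M\rtimes J$, where $J$ is the centralizer of $t$.
\end{proof}

From now on constants may depend on the data in Lemma \ref{lem:quotient}.

\begin{theorem}\label{thm:converse}
For infinitely many $k$ there is a map $f_k$ from $S$ to a finite symmetric group with
\[
\df(f_k)\le C\exp(-k/C)\qquad\text{and}\qquad\dist(f_k)\ge\frac1{Ck}.
\]
\end{theorem}
\begin{proof}
Put $M_k=(t^k-1)M$. The group $G_1$ acts transitively on $X_1=M/M_k$ by affine maps, through $M\rtimes J$. By Kronecker's theorem, $t$ has an eigenvalue of modulus greater than $1$. By equidistribution, there are infinitely many $k$ for which $\lambda^k$ stays a fixed distance from $1$ for every eigenvalue $\lambda$ of modulus $1$. We consider only large $k$ of this kind. For them,
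\[
|X_1|=|\det(t^k-1)|\ge\exp(k/C).
\]

Let $\tilde M$ and $L$ be the preimages of $M$ and $M_k$ in $G_1$. Then $L$ acts trivially on $X_1$, and $\tilde M/L$ acts simply transitively. Let $b_1,\dots,b_d$ be a basis of $M$. The kernel of $G_1\to M\rtimes J$ is finitely generated, and $M_k$ is generated by the commutators of $t^k$ with the $b_i$. So $L$ has at most $C$ generators, each of length at most $Ck$.

Also $\tilde M/L$ has a transversal $\mathcal U$ consisting of elements of length at most $Ck$. To see this, let $p$ be the characteristic polynomial of $t$. It is invertible in $\R[x]/(x^k-1)$. Dividing by $p$ and rounding, we can reduce any element of $\Z[x]/(x^k-1)$ modulo $p$ to one whose coefficients are bounded by a constant. So each class in $M/M_k$ contains an element $\sum_i\sum_{j<k}c_{ij}t^jb_i$ with $|c_{ij}|\le C$. By Horner's rule this element has length at most $Ck$.

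Let $X=G\times_{G_1}X_1\supseteq X_1$, and put $n=|X|$. Fix $x_0\in X$ and let $Y=X\setminus\{x_0\}$. Define $f_k:S\to\Sym(Y)$ by $f_k(s)y=sy$, unless $sy=x_0$, in which case $f_k(s)y=sx_0$. Then $\df(f_k)\le C/n$.

Suppose that an action $\sigma$ of $G$ on $Y$ is within $\eps$ of $f_k$. For $g\in G$, the equation $\sigma(g)y=gy$ fails at no more than $C|g|(\eps n+1)$ points. Suppose that $\eps k$ is below a small enough constant. By averaging, some $y\in X_1\cap Y$ is fixed by $\sigma(L)$ and satisfies $\sigma(u)y=uy$ for at least nine tenths of the $u\in\mathcal U$.

The orbit $Y_1=\sigma(\tilde M)y$ contains nine tenths of $X_1$, and its size divides $|X_1|$. So $|Y_1|=|X_1|$. For each generator $g$ of $G_1$, the set $\sigma(g)Y_1$ is an $\tilde M$-orbit that meets $Y_1$. Hence $Y_1$ is a $G_1$-orbit, and so the size of $\sigma(G)y$ divides $n$. On the other hand, $\sigma(G)y$ contains the translates of $Y_1$ by a fixed transversal for $G/G_1$, and these cover more than half of $X$. Thus $|\sigma(G)y|=n$. This is impossible, since $|Y|=n-1$.
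\end{proof}

Theorems \ref{thm:perm} and \ref{thm:converse} combine to give the following.

\begin{corollary}\label{cor:char}
A virtually polycyclic group is polynomially permutation stable if and only if it is virtually nilpotent.
\end{corollary}

All virtually polycyclic groups are permutation stable \cite[Corollary 8.2]{BLT}. So $\Z^2\rtimes\Z$, with a hyperbolic action, is a finitely presented group that is permutation stable but not polynomially so.

\section{Questions and Comments}\label{sec:comments}

Three problems are suggested by these results.

\begin{question}
What are the best exponents in Theorems \ref{thm:perm} and \ref{thm:HS} for the integer Heisenberg group?
\end{question}
Our exponents are very small, because each step of the induction composes several polynomials. Some decay with the size of the group is unavoidable. For permutations, the exponent of $\Z^d$ tends to zero as $d$ grows \cite{BM}.

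\begin{question}
Is $\Z^2\rtimes\Z$, with a hyperbolic action, polynomially Hilbert--Schmidt stable?
\end{question}
This group is Hilbert--Schmidt stable \cite{LV}. The proof of Theorem \ref{thm:converse} counts points in orbits, and we do not see a unitary version of it.

\begin{question}
Does Corollary \ref{cor:char} hold for all finitely presented amenable groups?
\end{question}
We used polynomial growth at nearly every step of Section \ref{sec:perm}. A counterexample would therefore need a different method.

\end{document}
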